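\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\demo}{\noindent\textit{Proof: }}
\newcommand{\rema}{\noindent\textit{Remark: }}
\newcommand{\cqfd}{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Rr}{\mathcal R}
\newcommand{\Ss}{\mathcal S}
\newcommand{\inv}{^{-1}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title{Quasi-isometric embeddings of an exotic affine building}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

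\begin{center}\textbf{Résumé}\end{center}
Un immeuble affine épais, irréductible, localement fini, de dimension 2 et admettant un réseau est de Bruhat--Tits dès qu'il se plonge quasi-isométriquement dans un produit fini d'espaces symétriques et d'immeubles affines irréductibles de dimension au moins 3. Le rang du but est arbitraire. Ce résultat découle d'un énoncé valable en l'absence de tout groupe.

\begin{center}\textbf{Abstract}\end{center}
Let $X$ be a thick, locally finite affine building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$ that admits a lattice. We prove that $X$ is a Bruhat--Tits building if and only if it embeds quasi-isometrically in a finite product of symmetric spaces and irreducible affine buildings of dimension at least 3. The rank of the product is arbitrary and no equivariance is assumed. Hence a uniform lattice of an exotic building embeds quasi-isometrically in no finite product of linear groups over local fields. The theorem comes from a statement that needs no group: such an embedding forces transitive root groups in a limit of $X$. We also exhibit an exotic building, with a vertex-transitive automorphism group, that does embed.

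\tableofcontents

\section{Introduction}

A projective plane is Desarguesian exactly when it lies in a projective space of higher dimension. We prove a large-scale version of this fact for affine buildings. Let $X$ be a thick, locally finite, irreducible affine building of dimension 2 whose automorphism group contains a lattice. Suppose that $X$ embeds quasi-isometrically in a finite product of symmetric spaces, trees, Bruhat--Tits buildings over local fields, and thick irreducible affine buildings of dimension at least 3. Then $X$ is itself a Bruhat--Tits building (Theorem \ref{th:lattice}). The rank of the product is not bounded, and the three types $\tilde A_2$, $\tilde C_2$, $\tilde G_2$ are treated together.

Exotic buildings are the reason for seeking arguments that use no group, as Charignon does for compactifications in \cite{Cha}. Our main argument is of this kind. For any $X$, with or without automorphisms, an embedding as above forces a pointed limit of $X$ to satisfy the Moufang condition at one chamber at infinity (Theorem \ref{th:nogroup}). This gives an obstruction that can be read in the links. For instance, an $\tilde A_2$-building whose links are all Hughes planes has no such embedding. The lattice serves only to spread the Moufang condition to all chambers. It cannot be replaced by an arbitrary cocompact group: some of Van Maldeghem's exotic buildings \cite{VM} do embed in Bruhat--Tits buildings (Proposition \ref{prop:example}).

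Quasi-isometries between affine buildings were described by Kleiner and Leeb \cite{KL}. Quasi-isometric embeddings between spaces of \emph{equal} rank were studied by Fisher and Whyte \cite{FW}, then in \cite{Ng,BN}. These rigidity results rest on the structure of quasi-flats of maximal dimension. That tool is lost when the rank increases, and Fisher and Whyte point out that it is then unclear whether any rigidity remains. On the algebraic side, Bader, Caprace and Lécureux \cite{BCL} proved that a uniform lattice of an exotic $\tilde A_2$-building has no infinite linear image. Theorem \ref{th:lattice} is the geometric counterpart of their result. It does not follow from non-linearity, as the simple groups of Burger and Mozes \cite{BM} are quasi-isometric to Bruhat--Tits buildings. It also contrasts with the hyperbolic case. Every hyperbolic group embeds quasi-isometrically in a real hyperbolic space \cite{BS} and in a finite product of trees \cite{BDS}, whereas we obtain CAT(0) groups that embed in no finite product of symmetric spaces and Bruhat--Tits buildings over local fields.

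We only look at the apartments that contain a fixed chamber at infinity, which are those on which the $AN$-maps of \cite{FW} are linear. At a suitable place and scale, a Lipschitz map is almost affine on most of them. This step is the coarse differentiation of Eskin, Fisher and Whyte \cite{EFW}. Differentiation was used to obstruct embeddings by Pauls \cite{Pau} and by Cheeger and Kleiner \cite{CK}. The measures on apartments, and the use of projectivities to detect the Moufang property, come from \cite{BCL}; see also \cite{LW}. The commutation argument in Section \ref{sec:diff} is related to the high entropy method of Einsiedler and Katok \cite{EK}. One intermediate result holds in every generalized polygon and may be useful elsewhere. It is a family of identities in four apartments that implies the existence of root elations (Proposition \ref{prop:criterion}). It takes the place of the theorem of Schleiermacher used in \cite{BCL}, which is special to projective planes.

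Section \ref{sec:data} fixes the source and the target and states the results we quote. Section \ref{sec:polygons} deals with generalized polygons, and Section \ref{sec:random} with random apartments. In Section \ref{sec:diff} we differentiate the embedding. The theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:example} describes the exotic building that embeds.

\section{The initial data}\label{sec:data}

\subsection{Conventions, notation}

Throughout, $X$ is a thick, locally finite building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$, with its CAT(0) metric and its complete system of apartments. Its building at infinity $\partial X$ is a thick generalized $m$-gon, with $m=3$, $4$ or $6$. We call $X$ \emph{Bruhat--Tits} if $\partial X$ is Moufang, and \emph{exotic} otherwise. In the first case $X$ is the building of a simple algebraic group over a non-archimedean local field \cite[Chapter 28]{We2}. A \emph{lattice} of $X$ is a discrete group $\Gamma$ of automorphisms such that $\sum|\Gamma_x|\inv<\infty$, where $x$ runs over representatives of the orbits of vertices. It is \emph{uniform} if there are finitely many orbits.

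Let $\Sigma$ be the Coxeter complex of $X$. We choose a special vertex $0$ and regard $\Sigma$ as a vector space. Let $\Lambda$ be the lattice of translations of the affine Weyl group. The walls through $0$ cut $\Sigma$ into closed sectors $C_i$, $i\in\Z/2m$, numbered cyclically, and we put $C=C_0$. Let $a_i$ be the unit vector of $C_{i-1}\cap C_i$, so that $a_{i+m}=-a_i$. We fix $\rho\in\Lambda$ in the interior of $C$.

An \emph{embedding} of a subcomplex of $\Sigma$ is a type-preserving isometric map into $X$. A \emph{marked apartment} is an embedding $F$ of $\Sigma$, and $\A$ is the space of marked apartments. We write $c_i(F)$ for the chamber at infinity of $F(C_i)$. A subset of $\Sigma$ is \emph{enclosed} if it is an intersection of half-apartments and contains a chamber. A wall \emph{cuts} such a set if it meets its interior. We use the following standard facts (\cite[Theorem 3.6]{Ro}, \cite[Section 4]{Cha}, and \cite[Theorem 2.4]{Par} for the last one).
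\begin{itemize}
\item Every embedding of an enclosed set extends to $\Sigma$.
\item A half-apartment and a chamber having a panel on its wall lie in a common apartment.
\item Two marked apartments that agree on a non-empty set of chambers agree on the smallest enclosed set containing it, called its enclosure.
\item The number of chambers of $X$ containing a panel depends only on the type of the panel.
\end{itemize}

\subsection{The Moufang condition at a chamber}

We view a thick generalized $m$-gon $\Delta$ as a bipartite graph whose edges are the chambers. Paths are always without backtracking. A \emph{root} is a path of $m$ chambers. Its \emph{root group} consists of the type-preserving automorphisms that fix every chamber through an interior vertex of the path. The root is \emph{Moufang} if this group is transitive on the apartments containing the root, and $\Delta$ is Moufang if all its roots are.

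\begin{defin}
The polygon $\Delta$ is \emph{Moufang at a chamber} $c$ if every root of which $c$ is the second chamber, counted from either end, is Moufang.
\end{defin}

Thus $\Delta$ is Moufang if and only if it is Moufang at every chamber. A projective plane is Moufang at the flag $(p,L)$ if and only if it is $(p,L)$-transitive.

\subsection{The target}\label{sub:target}

\begin{defin}
A \emph{target} is a finite product, with the $\ell^2$ metric, of irreducible symmetric spaces of non-compact type of rank at least $3$ and of thick irreducible affine buildings of dimension at least $3$. The buildings need not be locally finite.
\end{defin}

The following spaces embed quasi-isometrically in a target, and hence so do their finite products.
\begin{itemize}
\item Euclidean spaces and symmetric spaces of non-compact type embed in $\SL_n(\R)/\mathrm{SO}(n)$ for large $n$.
\item A simplicial tree of any valence embeds in the building of $\SL_4(\kappa((t)))$, for a large enough field $\kappa$.
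\item The building of a reductive group over a non-archimedean local field $K$ embeds in that of $\SL_n(K)$ for large $n$ \cite{La}.
\item The group $\GL_n(K)$ over any local field, with a word metric, is quasi-isometric to one of the preceding spaces or to a product of two of them.
\end{itemize}

\subsection{Asymptotic cones of a target}\label{sub:cones}

Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. Let $Y_\omega$ be an asymptotic cone of a target $Y$, with arbitrary base points and scales tending to infinity. By \cite[Sections 4.2, 4.6 and 5]{KL}, $Y_\omega$ is a CAT(0) Euclidean building with the same Weyl group as $Y$, each of its flats lies in an apartment, and its Tits boundary $\partial Y_\omega$ is a spherical building.

This spherical building is thick. For symmetric factors this is part of \cite[Theorem 5.2.1]{KL}. In a building factor, an apartment through the base point has walls of every direction at bounded distance from that point, and the building branches along them. So all panels of one apartment at infinity are thick, and every other panel is opposite to one of these.

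Therefore $\partial Y_\omega$ is a join of thick irreducible spherical buildings of rank at least 3. By a theorem of Tits these are Moufang \cite[Theorem 11.6]{We1}. Let $\G$ be the group generated by all the root groups. Fix an apartment and regard its roots $r$ as linear forms, with root groups $U_r$. For a point $\xi$ of this apartment put $U_\xi=\langle U_r\mid r(\xi)>0\rangle$. We need two standard properties (\cite[Section 6.1]{BT}, \cite[Chapter 7]{AB}).
\begin{itemize}
\item[(U1)] The group $U_\xi$ fixes pointwise the simplex carrying $\xi$, is normalized by the stabilizer of $\xi$ in $\G$, and acts simply transitively on the antipodes of $\xi$.
\item[(U2)] Once the roots are ordered, each $u\in U_\xi$ is uniquely a product of elements $u_r\in U_r$ with $r(\xi)>0$. It fixes a point $\eta$ of the apartment if and only if $u_r=1$ whenever $r(\eta)<0$.
\end{itemize}

\section{Some general results on generalized polygons}\label{sec:polygons}

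In this section $\Delta$ is any thick generalized $m$-gon with $m\geq3$, and $c$ is a chamber with vertices $v_0,v_1$.

\subsection{Splicing and transport}

An apartment is \emph{vertical} if it contains $c$. Let $\Oo$ be the set of vertical apartments. We number the chambers $c_i(F)$, $i\in\Z/2m$, of $F\in\Oo$ cyclically, so that $c_0=c$ and $c_1$ contains $v_1$. The vertex common to $c_{i-1}$ and $c_i$ is $v_i$. Every chamber is of the form $c_i(F)$, and $i$ depends only on the chamber. If $|i|<m$, the chamber $c_i(F)$ determines the path $c_0,\dots,c_i$. A path of at most $m+1$ chambers lies in an apartment, which is unique if there are exactly $m+1$ chambers.

\begin{defin}
For $F,G\in\Oo$ and $0\leq j\leq m$, the \emph{splice} $F*_jG$ is the vertical apartment containing the chambers $c_0,\dots,c_j$ of $F$ and the chambers $c_{j-m},\dots,c_0$ of $G$.
\end{defin}

For $1\leq j\leq m$, a \emph{$j$-class} is the set of vertical apartments containing a given root $c_{j-m},\dots,c_{j-1}$. A member of the class is determined by $c_j$, which can be any chamber through $v_j$ other than $c_{j-1}$. It is also determined by $c_{j-m-1}$, which can be any chamber through $v_{j-m}$ other than $c_{j-m}$.

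\begin{defin}
If two $j$-classes have the same $c_{j-1}$, we match their members having the same $c_j$. If they have the same $c_{j-m}$, we match their members having the same $c_{j-m-1}$. Both bijections are called \emph{transports}.
\end{defin}

\rema When $\Delta=\partial X$, the chambers through $v_j$ are the ends of a tree, which is a façade of the polygonal compactification \cite{Cha}. Transports are then induced by perspectivities between these trees.

\subsection{A candidate for an elation}

Fix $A,B\in\Oo$ and let $\Rr$ be the $2$-class of $A$. For $G\in\Rr$ put
\[G_1=G*_2B,\qquad G_2=B*_1G_1,\qquad G_3=G_2*_2A,\qquad \sigma G=A*_1G_3 .\]
The apartments $G,G_1,G_2,G_3,\sigma G$ lie in the $2$-classes of $A$, $A*_1B$, $B$, $B*_1A$, $A$ respectively, and each step is a transport. So $\sigma=\sigma_{A,B}$ is a permutation of $\Rr$.

\begin{lemma}\label{lem:trans}
For all $G,G'\in\Rr$ there is $B\in\Oo$ with $\sigma_{A,B}G=G'$.
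\end{lemma}

\demo Write $c_1=c_1(A)$, and choose a chamber $c_1'\neq c_0,c_1$ through $v_1$. Let $H_3$ be the apartment containing $c_1'$ and the chambers $c_{1-m},\dots,c_0$ of $G'$. The path $c_2(H_3),c_1',c_1,c_2(G)$ has $4\leq m+1$ chambers, so it lies in an apartment. Let $y$ be the vertex opposite $v_1$ in that apartment.

Consider the root from $v_1$ to $y$ that begins with $c_0$. Together with $c_1$ it spans a vertical apartment $H_1$, and together with $c_1'$ it spans a vertical apartment $H_2$. By the choice of $y$ we have $c_2(H_1)=c_2(G)$ and $c_2(H_2)=c_2(H_3)$. Taking $B=H_2$ gives $G_1=H_1$, $G_2=H_2$, $G_3=H_3$ and $\sigma G=G'$.\cqfd

We now extend $\sigma$ to $\Oo$. For $F\in\Oo$ define the \emph{chain} of $F$ by
\[F_l=(A*_1F)*_lA\quad(2\leq l\leq m),\qquad F_{m+1}=F .\]
Note that $F_2\in\Rr$ and $F_m=A*_1F$. Then put
\[K_2=\sigma F_2,\qquad K_l=K_{l-1}*_{l-1}F_l\quad(3\leq l\leq m),\qquad K_{m+1}=F*_1K_m .\]

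\begin{defin}
We set $\tau F=\tau_{A,B}F=K_{m+1}$. The \emph{constituents} of $\tau F$ are the $2m+3$ apartments $F_l$, $K_l$ $(2\leq l\leq m+1)$ and $G_1,G_2,G_3$ for $G=F_2$.
\end{defin}

\begin{lemma}\label{lem:tau}
\begin{enumerate}
\item For $3\leq l\leq m+1$, the apartments $F_{l-1}$ and $F_l$ lie in a common $j$-class, with $j=l$ if $l\leq m$ and $j=1$ if $l=m+1$. A transport takes them to $K_{l-1}$ and $K_l$.
\item The map $\tau$ is a permutation of $\Oo$ that extends $\sigma$, and $c_1(\tau F)=c_1(F)$.
\item If $3\leq l\leq m$ and $F$ contains the chambers $c_{l-m},\dots,c_1$ of $A$, then $c_{l-m-1}(\tau F)=c_{l-m-1}(F)$.
\end{enumerate}
\end{lemma}

\demo For $2\leq l\leq m$, both $F_l$ and $K_l$ contain the chambers $c_{l-m},\dots,c_1$ of $A$, by induction on $l$. Let $3\leq l\leq m$. The apartments $F_{l-1},F_l$ share $c_0,\dots,c_{l-1}$, and so do $K_{l-1},K_l$. So each pair lies in an $l$-class, and the two classes have the same $c_{l-m}$. Moreover $F_{l-1}$ and $K_{l-1}$ both contain $c_{l-m-1}(A)$, and $F_l$ and $K_l$ share $c_{l-m-1}$ by definition. For $l=m+1$, each pair lies in a $1$-class, $F_m$ and $K_m$ share $c_1$, and so do $F$ and $\tau F$. This proves 1.

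It also shows that $(K_l)$ is the chain of $\tau F$. The map
\[F\longmapsto\big(F_2,\ c_{2-m}(F_3),\ \dots,\ c_{-1}(F_m),\ c_1(F)\big)\]
is a bijection from $\Oo$ onto a product of sets that depend only on $A$, because the chain can be rebuilt term by term from these data. In these coordinates $\tau$ acts as $\sigma$ on the first factor and trivially on the others.

If $2\leq l\leq m$ and $F$ contains $c_{l-m},\dots,c_1$ of $A$, then $F_l=\dots=F_{m+1}$, and hence $K_l=\dots=K_{m+1}$. The case $l=2$ completes 2, and the other cases give 3.\cqfd

The next lemma is the way in which the target will act on $\tau$.

\begin{lemma}\label{lem:increments}
Let $\varphi$ be a map from a subset $\Ss\subset\Oo$ to a group, with the following property.
\begin{itemize}
\item[\textup{(T)}] If a transport takes $G,G'\in\Ss$ to $H,H'\in\Ss$, then $\varphi(G)\inv\varphi(G')=\varphi(H)\inv\varphi(H')$.
\end{itemize}
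If $\Ss$ contains the constituents of $\tau F$ and of $\tau F'$, then $\varphi(\tau F)\inv\varphi(\tau F')=\varphi(F)\inv\varphi(F')$.
\end{lemma}

\demo The equality in (T) can be written $\varphi(H)\varphi(G)\inv=\varphi(H')\varphi(G')\inv$. By Lemma \ref{lem:tau}, the element $\varphi(K_l)\varphi(F_l)\inv$ is therefore independent of $l$. So $\varphi(\tau F)\varphi(F)\inv=\varphi(\sigma F_2)\varphi(F_2)\inv$, and likewise for $F'$. Applying (T) to the four transports that make up $\sigma$ shows that the right-hand side is the same for $F$ and for $F'$.\cqfd

\subsection{A criterion for the existence of elations}

\begin{prop}\label{prop:criterion}
Suppose that for all $A,B,F,H\in\Oo$ and $1\leq j\leq m-1$, the map $\tau=\tau_{A,B}$ satisfies
\begin{equation}\label{eq:id}
c_j\big(\tau(F*_jH)\big)=c_j(\tau F),\qquad c_{j-m}\big(\tau(H*_jF)\big)=c_{j-m}(\tau F).
\end{equation}
Then every root $c_{2-m},\dots,c_0,c_1$ is Moufang. If \eqref{eq:id} also holds after exchanging $v_0$ and $v_1$, then $\Delta$ is Moufang at $c$.
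\end{prop}

\demo If $c_j(H)=c_j(F)$ then $H=F*_jH$, and if $c_{j-m}(H)=c_{j-m}(F)$ then $H=H*_jF$. The chamber $c_m(F)$ determines $F$. So by \eqref{eq:id} the rule $c_i(F)\mapsto c_i(\tau F)$ defines a map on the chambers of $\Delta$. It is surjective because $\tau$ is.

It is also injective. This is clear in positions $0$ and $m$. Suppose $c_j(\tau F)=c_j(\tau H)$ with $1\leq j\leq m-1$. Then $\tau(H*_jF)$ has the same $c_j$ and the same $c_{j-m}$ as $\tau F$, so it equals $\tau F$. Hence $H*_jF=F$, that is, $c_j(H)=c_j(F)$. The case of $c_{j-m}$ is symmetric.

A vertex of $\Delta$ is determined by its type and by the chamber through it nearest to $c$. Any other chamber through the vertex lies with that one in a vertical apartment. So our bijection of chambers comes from a type-preserving automorphism of $\Delta$. By Lemma \ref{lem:tau}, it fixes all chambers through $v_1$ and through the vertices $v_{3-m},\dots,v_0$ of $A$. It therefore belongs to the root group of the root $c_{2-m},\dots,c_1$ of $A$, and it acts on $\Rr$ as $\sigma_{A,B}$. Lemma \ref{lem:trans} gives transitivity. Since $A$ is arbitrary, the proposition follows.\cqfd

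\section{Random apartments}\label{sec:random}

We return to the building $X$. The measures of this section are those of \cite{BCL,LW}, and we prove the few properties we need.

\subsection{Counting extensions}

For a wall $M$ of $\Sigma$, let $q_M+1$ be the number of chambers of $X$ on a panel having the type of a panel of $M$. The proof below, applied to a half-apartment, shows that the choice of panel does not matter.

\begin{lemma}\label{lem:count}
Let $K\subset K'$ be enclosed sets. Suppose that only finitely many walls $M_1,\dots,M_s$ cut $K'$ without cutting $K$. Then every embedding of $K$ has exactly $q_{M_1}\cdots q_{M_s}$ extensions to $K'$.
\end{lemma}

\demo If $K\neq K'$, choose a chamber $d$ of $K'$ outside $K$ and adjacent to a chamber $d_0$ of $K$, along a wall $M$. The set $K$ lies on one side of $M$. The enclosure of $K\cup d$ is cut by $M$, by the walls cutting $K$, and by no others. An extension to this enclosure is determined by the image of $d$. Each of the $q_M$ possible images occurs: extend the embedding to the half-apartment bounded by $M$ that contains $K$, then add the chosen chamber. Induction on $s$ concludes.\cqfd

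\begin{defin}
For $E\in\A$ and $b\in\Lambda$, let $\Oo(E,b)$ be the set of marked apartments that agree with $E$ on $b+C$. Let $\mu_{E,b}$ be the probability measure on $\Oo(E,b)$ under which, for every $l\geq0$, the restriction to $b-l\rho+C$ is uniformly distributed.
\end{defin}

These conditions are compatible by Lemma \ref{lem:count}. The same lemma shows that for $b'\in\Lambda\cap(b-C)$, the measure $\mu_{E,b}$ conditioned on the restriction of $F$ to $b'+C$ is $\mu_{F,b'}$.

We identify $F\in\Oo(E,b)$ with its boundary, which is a vertical apartment of $\partial X$ for the chamber $c=c_0(E)$. The two meanings of $c_i(F)$ then agree. Two members of $\Oo(E,b)$ with the same $c_i$ agree on $b+C_i$.

\subsection{Splicing random apartments}

\begin{prop}\label{prop:product}
Let $0\leq j\leq m$. The set $\Oo(E,b)$ is stable under $*_j$, and the chambers $c_j(F)$ and $c_{j-m}(F)$ are independent under $\mu_{E,b}$. Consequently the map $(F,G)\mapsto(F*_jG,\,G*_jF)$ preserves $\mu_{E,b}\otimes\mu_{E,b}$.
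\end{prop}

\demo We may assume $b=0$ and $1\leq j\leq m-1$. Put $D^+=C_0\cup\dots\cup C_j$ and $D^-=C_{j-m}\cup\dots\cup C_0$. Knowing $c_j(F)$ is the same as knowing $F$ on $D^+$, and likewise for $c_{j-m}(F)$ and $D^-$.

Let $K^\pm=D^\pm\cap(-l\rho+C)$, and let $K$ be the enclosure of $K^+\cup K^-$. Among the walls that do not cut $C$, those cutting $K^+$ are parallel to one of $a_1,\dots,a_j$, and those cutting $K^-$ are parallel to one of $a_{j+1},\dots,a_m$. Those cutting $K$ form the union of these two disjoint sets. By Lemma \ref{lem:count}, the number of extensions of $E|_C$ to $K$ is the product of the numbers of extensions to $K^+$ and to $K^-$. The restriction map is injective, so it is a bijection onto the product.

As $l\to\infty$ the sets $K$ exhaust $\Sigma$, because $D^+\cup D^-$ contains two opposite sectors. Hence $F\mapsto(F|_{D^+},F|_{D^-})$ identifies $(\Oo(E,0),\mu_{E,0})$ with a product of two probability spaces.\cqfd

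\begin{lemma}\label{lem:law}
If $A,B,F$ are independent with law $\mu=\mu_{E,b}$, then every constituent of $\tau_{A,B}F$ has law $\mu$.
\end{lemma}

\demo Give each $j$-class its conditional measure. By Proposition \ref{prop:product}, the law of $c_j$ in a class depends only on $c_{j-1}$. By the same proposition for $j-1$, the law of $c_{j-m-1}$ depends only on $c_{j-m}$. So transports preserve these measures.

The apartments $A*_1F$ and $F*_1A$ are independent with law $\mu$, and $F_l=(A*_1F)*_l(F*_1A)$ for $2\leq l\leq m$. Thus each $F_l$ has law $\mu$.

Now condition on $A$ and $B$. The apartment $F_m$ has the law $\mu$ conditioned on $c_1=c_1(A)$. Revealing $c_2(F_m),\dots,c_m(F_m)$, and then $c_1(F)$, reveals $F_2,\dots,F_{m+1}$ in turn. So $F_2$ is drawn from the measure of $\Rr$, and each later $F_l$ is drawn from the measure of the class of $F_{l-1}$ named in Lemma \ref{lem:tau}. Since $\sigma$ and the transports preserve these measures, $(K_l)$ has the same law as $(F_l)$.

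Finally, $G_1,G_2,G_3$ are drawn from the measures of the $2$-classes of $A*_1B$, $B$, $B*_1A$. These three apartments have law $\mu$, and therefore so do $G_1,G_2,G_3$.\cqfd

\subsection{The measure attached to a lattice}

A probability measure $P$ on $\A$ is \emph{admissible} if, conditionally on $F|_C$, the law of $F$ is $\mu_{F,0}$. For example, every $\mu_{E,0}$ is admissible. If $P$ is admissible and $b\in\Lambda\cap(-C)$, then conditionally on $F|_{b+C}$ the law of $F$ is $\mu_{F,b}$.

\begin{lemma}\label{lem:stationary}
Let $\Gamma$ be a type-preserving lattice of $X$. There is an admissible $P$ such that, for every $\Gamma$-invariant Borel set $\B\subset\A$, the probability $P\big(F(\cdot+b)\in\B\big)$ does not depend on $b\in\Lambda$. It is positive if $\B$ is open and non-empty.
\end{lemma}

\demo For a finite enclosed set $K$ and an embedding $e$ of $K$, put $\nu\{F\mid F|_K=e\}=\prod q_M\inv$, the product being over the walls that cut $K$. By Lemma \ref{lem:count} this defines a measure $\nu$ on $\A$. It has full support and is invariant under $\Gamma$ and $\Lambda$. Given $F$ on a finite enclosed set, all extensions across a further wall are equally likely. Letting that set increase to $C$, we see that the conditional law of $F$ given $F|_C$ is $\mu_{F,0}$.

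Let $x$ run over representatives of the orbits of vertices having the type of $0$. Let $P$ be the finite measure $\sum_x|\Gamma_x|\inv\,\nu|_{\{F(0)=x\}}$, normalized. It is admissible. The function
\[\theta(x,y)=\nu\{F\mid F(0)=x,\ F(b)=y,\ F(\cdot+b)\in\B\}\]
is $\Gamma$-invariant. Counting the orbits of pairs in two ways gives
\[\sum_{x\bmod\Gamma}|\Gamma_x|\inv\sum_y\theta(x,y)=\sum_{y\bmod\Gamma}|\Gamma_y|\inv\sum_x\theta(x,y).\]
Up to the normalizing constant, the left side is $P(F(\cdot+b)\in\B)$. By the $\Lambda$-invariance of $\nu$, the right side is $P(\B)$.\cqfd

\section{Differentiation along vertical apartments}\label{sec:diff}

From now on $f:X\to Y$ is a quasi-isometric embedding into a target. There is a constant $L$ such that $f\circ F$ is $L$-Lipschitz on $\Lambda$ for every $F\in\A$.

\subsection{Straight apartments}

For $g:\Lambda\to Y$ and $x,u\in\Lambda$ put
\[D_g(x,u)=d\big(g(x),g(x+u)\big)^2+d\big(g(x+u),g(x+2u)\big)^2-\tfrac12\,d\big(g(x),g(x+2u)\big)^2 .\]
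This number is non-negative. It vanishes exactly when $g(x+u)$ is a midpoint of $g(x)$ and $g(x+2u)$.

\begin{defin}
Let $k\geq1$, $b\in\Lambda$, and let $n$ be a positive multiple of $k!$. A marked apartment $F$ is \emph{$k$-straight at $(b,n)$} if $D_{f\circ F}(b+nx,ne)\leq n^2/k$ for all $x,e\in\frac1{k!}\Lambda$ of norm at most $k$.
\end{defin}

\begin{lemma}\label{lem:diff}
For all $k\geq1$ and $\varepsilon>0$ there is a finite set of pairs $(b,n)$, with $b\in\Lambda\cap(-C)$ and $n\geq k^2$, such that every $F\in\A$ is $k$-straight at all but a proportion $\varepsilon$ of them.
\end{lemma}

\demo Take the pairs with $n=2^ik^2k!$, $0\leq i<J$, and $b$ in a large box $Q\subset\Lambda\cap(-C)$. Let $g=f\circ F$, and let $I(u)$ be the mean of $d(g(b),g(b+u))^2$ over $b\in Q$. Fix $J$, $x$ and $e$. As $Q$ grows, the mean of $n^{-2}D_g(b+nx,ne)$ over $b\in Q$ is
\[2\left(\frac{I(ne)}{n^2}-\frac{I(2ne)}{(2n)^2}\right)+o(1),\]
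uniformly over $L$-Lipschitz maps $g$. The sum over $i$ telescopes, so the mean over all pairs $(b,n)$ is at most $2L^2k^2/J+o(1)$. The number of pairs $(x,e)$ depends only on $k$. Choose $J$ large, then $Q$ large, and apply Markov's inequality.\cqfd

\begin{prop}\label{prop:select}
Let $P$ be admissible, and let $\B\subset\A$ be a Borel set with $\inf_{b\in\Lambda}P(F(\cdot+b)\in\B)>0$. For all $k\geq1$ and $\varepsilon>0$ there are $E\in\B$ and $n\geq k^2$ such that the apartments which are not $k$-straight at $(k\rho,n)$ have $\mu_{E,k\rho}$-measure at most $\varepsilon$.
\end{prop}

\demo Let $\eta>0$ be smaller than the infimum. By Lemma \ref{lem:diff} and Fubini's theorem, there is a pair $(b,n)$ such that the set $Z$ of apartments not $k$-straight at $(b,n)$ has $P(Z)\leq\varepsilon\eta$. Since $P(Z)=\int\mu_{F,b}(Z)\,dP(F)$, we have $\mu_{F,b}(Z)\leq\varepsilon$ outside a set of probability at most $\eta$. So one such $F$ satisfies $F(\cdot+b-k\rho)\in\B$. Take $E=F(\cdot+b-k\rho)$.\cqfd

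\subsection{Passage to the asymptotic cone}\label{sub:phi}

Suppose that we are given, for every $k$, a marked apartment $E^k$ and a multiple $n_k\geq k^2$ of $k!$. Put $\Oo_k=\Oo(E^k,k\rho)$. Call $F\in\Oo_k$ \emph{straight} if it is $k$-straight at $(k\rho,n_k)$, and assume that each $\Oo_k$ has a straight member.

Let $X_\omega$ and $Y_\omega$ be the asymptotic cones with scales $n_k$, based at the points $E^k(k\rho)$ and at their images. The map $f$ induces a bi-Lipschitz embedding $f_\omega:X_\omega\to Y_\omega$.

Let $\Delta^*$ be the ultraproduct of the polygons $\partial X$, with the chambers $c_0(E^k)$ distinguished. It is a thick generalized $m$-gon, in which splices and transports are computed term by term. Let $\Ss$ be the set of its vertical apartments $F=(F^k)$ such that $F^k$ is a straight member of $\Oo_k$ for $\omega$-almost all $k$. Each $F\in\Ss$ defines a flat
\[F_\omega:\Sigma\to X_\omega,\qquad F_\omega(x)=\lim_\omega F^k(k\rho+n_kx).\]
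If $c_i(F)=c_i(G)$, then $F_\omega=G_\omega$ on $C_i$. In particular all these flats agree on $C$.

\begin{prop}\label{prop:phi}
There is a map $\varphi$ from $\Ss$ to a group which satisfies \textup{(T)} and has the following property. If $\varphi(F)\inv\varphi(F')=\varphi(H)\inv\varphi(H')$ and $c_i(F)=c_i(F')$, then $H_\omega=H'_\omega$ on $C_i$.
\end{prop}

\demo

\textit{First step: the maps $f_\omega\circ F_\omega$, $F\in\Ss$, are isometric embeddings for one and the same Euclidean norm on $\Sigma$.}

By straightness, $f_\omega\circ F_\omega$ preserves the midpoint of any two rational points. By continuity it preserves all midpoints. As $Y_\omega$ is uniquely geodesic, lines are mapped to geodesics at constant speed. The images of two parallel lines stay at bounded distance, so their speeds are equal. Hence the pulled-back distance comes from a norm. This norm is Euclidean, because the image is CAT(0) \cite[II.1.14]{BH}. It can be read on $C$, so it does not depend on $F$.

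\medskip
\textit{Second step: definition of $\varphi$.}

For $a\in\Sigma\setminus\{0\}$, let $\xi_a(F)\in\partial Y_\omega$ be the endpoint of the ray $t\mapsto f_\omega F_\omega(ta)$. These points form a geodesic circle. All the rays start at the base point, and $f_\omega$ is injective. So
\begin{equation}\label{eq:ray}
\xi_a(F)=\xi_a(F')\iff F_\omega(ta)=F'_\omega(ta)\text{ for all }t\geq0 .
\end{equation}
Fix $F^0\in\Ss$ and write $\xi_a=\xi_a(F^0)$. Choose an apartment of $Y_\omega$ containing $f_\omega F^0_\omega(\Sigma)$, and use the notation of \ref{sub:cones} for its boundary. Its roots restrict to linear forms on $\Sigma$. Choose $p$ in the interior of $C$, outside the kernels of those restrictions that are not zero. Put $U=U_{\xi_p}$.

For $F\in\Ss$, the point $\xi_{-p}(F)$ is an antipode of $\xi_p(F)=\xi_p$. By (U1) there is a unique $\varphi(F)\in U$ taking $\xi_{-p}$ to $\xi_{-p}(F)$. We claim that
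\begin{equation}\label{eq:phi}
\varphi(F)\,\xi_a=\xi_a(F)\quad\text{for all }a\neq0 .
\end{equation}
For $a$ near $p$, the point $\xi_a=\xi_a(F)$ lies in the simplex carrying $\xi_p$, so it is fixed by $\varphi(F)$. Take one such $a$ on each side of the ray through $p$. The rest of each circle consists of two arcs of length less than $\pi$, which join these two points to the antipode of $\xi_p$. Such an arc is the only geodesic between its ends, and $\varphi(F)$ is an isometry. This proves \eqref{eq:phi}.

By \eqref{eq:ray} and \eqref{eq:phi}, the element $\varphi(F)\inv\varphi(F')$ fixes $\xi_a$ if and only if $F_\omega$ and $F'_\omega$ agree on the ray through $a$. This gives the last assertion of the proposition.

\medskip
\textit{Third step: $\varphi$ satisfies \textup{(T)}.}

Let a transport between $j$-classes take $G,G'$ to $H,H'$. Put $a=a_j$ if it matches the chambers $c_j$, and $a=-a_j$ if it matches the chambers $c_{j-m-1}$. Set
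\[g=\varphi(G)\inv\varphi(G'),\quad h=\varphi(H)\inv\varphi(H'),\quad u=\varphi(G)\inv\varphi(H),\quad u'=\varphi(G')\inv\varphi(H'),\]
so that $gu'=uh$. Two members of a $j$-class share a half-plane bounded by the line $\R a$. Hence $g$ and $h$ fix both $\xi_a$ and $\xi_{-a}$.

The apartments $G$ and $H$ share the two sectors adjacent to $a$. So $u\in U$ fixes $\xi_{a'}$ for all $a'$ near $a$. By (U2), a root $r$ with $u_r\neq1$ is non-negative near $a$. It is not zero on $\Sigma$, since $r(p)>0$. Hence $r(a)>0$, and therefore $u\in U_{\xi_a}$. The same argument gives $u'\in U_{\xi_a}$.

By (U1), the element $h\inv g=(h\inv uh)\,u'^{-1}$ lies in $U_{\xi_a}$. It fixes the antipode $\xi_{-a}$, so it is trivial. Thus $g=h$.\cqfd

\section{The Moufang condition}\label{sec:proofs}

\subsection{Limits of the building}

Let $(E^k)$ be a sequence of marked apartments, and let $X'$ be the ultralimit of $(X,E^k(0))$ \emph{without rescaling}. Each ball of $X'$ around the base point is identified with the corresponding ball of $X$ for $\omega$-almost all $k$. The building axioms pass to the limit, so $X'$ is a thick, locally finite building of the same type as $X$. The $E^k$ converge to a marked apartment $E'$ of $X'$. We call $(X',E')$ a \emph{pointed limit} of $X$, and we put $c'=c_0(E')$.

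\begin{prop}\label{prop:core}
Suppose that $X$ embeds quasi-isometrically in a target. Let $P$ be admissible, and let $\B_k\subset\A$ be Borel sets with $\inf_bP(F(\cdot+b)\in\B_k)>0$ for each $k$. Then one can choose $E^k\in\B_k$ so that $\partial X'$ is Moufang at $c'$, and the link of $E'(0)$ is Moufang at the chamber pointing to $c'$.
\end{prop}

\demo Let $1/\delta_k$ be the number of extensions of an embedding of $k\rho+C$ to $-k\rho+C$. Apply Proposition \ref{prop:select} with $\varepsilon=\delta_k^4/31$ to obtain $E^k\in\B_k$ and $n_k$. We use the notation of \ref{sub:phi} and put $\mu_k=\mu_{E^k,k\rho}$.

We shall verify \eqref{eq:id} in $\partial X'$. Let $A,B,F,H$ be apartments of $\partial X'$ containing $c'$. They bound marked apartments of $X'$ that agree with $E'$ on $R\rho+C$, for some integer $R\geq0$. Fix $j$, and let $(\tilde F,i)$ be either $(F*_jH,\,j)$ or $(H*_jF,\,j-m)$. We must show that $c_i(\tau\tilde F)=c_i(\tau F)$.

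\medskip
\textit{First step: lifting one apartment to $X$.}

Fix $r\geq0$. For $\omega$-almost all $k$, the segment $F(t\rho)$, $-r\leq t\leq R+1$, is identified with a segment of $X$. It overlaps the ray $E^k(t\rho)$, $t\geq R$, for $R\leq t\leq R+1$. Their union is thus a geodesic ray, and it runs inside the sector from its origin to $c_0(E^k)$. Consider the marked apartments that map $-r\rho+C$ onto this sector. They follow the segment and agree with $E^k$ on $R\rho+C$. If $k\geq\max(r,R)$, they form a subset of $\Oo_k$ of measure at least $\delta_k$.

Let $r=r_k\leq k$ tend to infinity along $\omega$ slowly enough. We obtain, for $\omega$-almost all $k$, sets $\Oo_k(F)\subset\Oo_k$ of measure at least $\delta_k$. Any sequence $F^k\in\Oo_k(F)$ has a limit that agrees with $F$ on the line $\R\rho$. The enclosure of the chambers met by this line is $\Sigma$, so the limit is $F$. We define $\Oo_k(A)$, $\Oo_k(B)$ and $\Oo_k(H)$ in the same way.

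\medskip
\textit{Second step: choosing straight lifts.}

Let $A^k,B^k,F^k,H^k$ be independent with law $\mu_k$. Define $\tilde F^k$ and $\tau^k$ from them by the same formulas as $\tilde F$ and $\tau$. By Proposition \ref{prop:product}, $\tilde F^k$ has law $\mu_k$, and it is independent of $(A^k,B^k)$. By Lemma \ref{lem:law}, all constituents of $\tau^kF^k$ and of $\tau^k\tilde F^k$ have law $\mu_k$. There are at most $2(2m+3)\leq30$ of them. So the probability that one of them is not straight is less than $\delta_k^4$.

We can therefore choose the quadruple in $\Oo_k(A)\times\Oo_k(B)\times\Oo_k(F)\times\Oo_k(H)$ with all these constituents straight. Put $Z^k=\tau^kF^k$ and $\tilde Z^k=\tau^k\tilde F^k$. We have $c_i(F^k)=c_i(\tilde F^k)$. Lemma \ref{lem:increments}, applied in $\Delta^*$, and Proposition \ref{prop:phi} then give
\begin{equation}\label{eq:cone}
Z_\omega=\tilde Z_\omega\quad\text{on }C_i .
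\end{equation}

\textit{Third step: from the cone back to $X'$.}

The four chosen apartments lie in $\Oo(E^k,R\rho)$, which is stable under splicing. A splice of two members of this set agrees with one or the other on fixed sectors based at $R\rho$. So splicing commutes with the passage to the limit $X'$. Hence $Z^k$ and $\tilde Z^k$ converge to $\tau F$ and $\tau\tilde F$, and they agree at $R\rho$.

Suppose that $c_i(\tau F)\neq c_i(\tau\tilde F)$, and take $a$ in the interior of $C_i$. The points $\tau F(R\rho+t_0a)$ and $\tau\tilde F(R\rho+t_0a)$ are at some distance $s>0$, for some $t_0>0$. The same holds for $Z^k$ and $\tilde Z^k$, for $\omega$-almost all $k$. By convexity of the distance,
\[d\big(Z^k(R\rho+ta),\,\tilde Z^k(R\rho+ta)\big)\geq st/t_0\qquad(t\geq t_0).\]
Take $t=n_k$. Since $k=o(n_k)$, we get $Z_\omega(a)\neq\tilde Z_\omega(a)$, which contradicts \eqref{eq:cone}. This proves \eqref{eq:id} in $\partial X'$.

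\medskip
\textit{Conclusion.}

Reversing the numbering of the sectors $C_i$ does not affect the choice of $E^k$ and $n_k$. So \eqref{eq:id} also holds with $v_0$ and $v_1$ exchanged, and Proposition \ref{prop:criterion} shows that $\partial X'$ is Moufang at $c'$.

Taking germs at $0$ maps $\Oo(E',0)$ to the set of vertical apartments of the link of $E'(0)$. This map is onto, since the $m$ walls through $0$ can be crossed one at a time as in Lemma \ref{lem:count}. It commutes with splicing. The link therefore inherits the identities \eqref{eq:id}, and Proposition \ref{prop:criterion} applies to it as well.\cqfd

\begin{thm}\label{th:nogroup}
Let $X$ be a thick, locally finite, irreducible affine building of dimension $2$ that embeds quasi-isometrically in a target. For every chamber $c$ of $\partial X$ there is a pointed limit $(X',E')$ of $X$, taken along marked apartments with $c_0(E^k)=c$, such that $\partial X'$ is Moufang at $c_0(E')$. Moreover $X$ has a special vertex whose link is Moufang at some chamber.
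\end{thm}

\demo Apply Proposition \ref{prop:core} with $P=\mu_{E,0}$, where $c_0(E)=c$, and with $\B_k=\{F\mid c_0(F)=c\}$. The link of $E'(0)$ is isomorphic to a link of $X$.\cqfd

\begin{cor}
Let $X$ be a locally finite $\tilde A_2$-building in which no link is $(p,L)$-transitive for any flag $(p,L)$. Then $X$ embeds quasi-isometrically in no target.
\end{cor}

This applies, for example, when all links are Hughes planes.

\subsection{Buildings with a lattice}

\begin{thm}\label{th:lattice}
Let $X$ be a thick, locally finite, irreducible affine building of dimension $2$ that admits a lattice, uniform or not. The following are equivalent.
\begin{enumerate}
\item $X$ is a Bruhat--Tits building.
\item $X$ embeds quasi-isometrically in a thick irreducible affine building of dimension at least $3$.
\item $X$ embeds quasi-isometrically in a finite product of Euclidean spaces, symmetric spaces of non-compact type, simplicial trees, Bruhat--Tits buildings over local fields, and thick irreducible affine buildings of dimension at least $3$.
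\end{enumerate}
\end{thm}

\demo By \ref{sub:target}, 1 implies 2, and 2 clearly implies 3. Assume 3. By \ref{sub:target} again, $X$ embeds quasi-isometrically in a target. Passing to a subgroup of finite index, we may assume that the lattice $\Gamma$ preserves types. Let $P$ be given by Lemma \ref{lem:stationary}.

Let $c$ be any chamber of $\partial X$, and choose $E\in\A$ with $c_0(E)=c$. Let $\B_k$ be the set of $F\in\A$ such that, for some $\gamma\in\Gamma$, the apartment $\gamma F$ agrees with $E$ on the ball of radius $k$ around $0$. This set is open, non-empty and $\Gamma$-invariant, so Proposition \ref{prop:core} applies.

Choose $\gamma_k\in\Gamma$ such that $\gamma_kE^k$ agrees with $E$ on the ball of radius $k$. The $\gamma_k$ induce an isomorphism from $(X',E')$ to $(X,E)$. Hence $\partial X$ is Moufang at $c$. Since $c$ was arbitrary, $\partial X$ is Moufang.\cqfd

\begin{cor}
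A uniform lattice of an exotic building embeds quasi-isometrically in no finite product $\GL_{n_1}(K_1)\times\dots\times\GL_{n_s}(K_s)$, where the $K_i$ are local fields. In particular, there are simple \textup{CAT(0)} groups that have no such embedding.
\end{cor}

\demo The lattice is quasi-isometric to the building, and the product embeds in a target by \ref{sub:target}. Simple uniform lattices of exotic $\tilde C_2$-buildings exist by \cite{TMW} and \cite{LW}.\cqfd

\rema Products with exotic factors are not treated here. We do not know whether an exotic building with a lattice that embeds quasi-isometrically in such a product must embed in one of the factors.

\section{An exotic building that embeds}\label{sec:example}

We check that the conclusion of Theorem \ref{th:nogroup} cannot be improved to the full Moufang property, and that a cocompact group cannot replace the lattice in Theorem \ref{th:lattice}. The buildings below are of the kind constructed by Van Maldeghem \cite{VM}. We give a direct description, from which the embedding can be read off.

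\subsection{Construction}

Let $D$ be a finite semifield that is not a field, of dimension $d$ over its prime field $\mathbb F_p$. Put $K=\mathbb F_p((t))$ and $R=D((t))$, with the $t$-adic valuation $v$. Let $N=R^3$ with the group law
\[(x,y,z)(x',y',z')=(x+x',\ y+y',\ z+z'+xy').\]
Let $\Sigma$ be of type $\tilde A_2$. Let $\alpha,\beta$ be the simple roots, positive on $C$, normalized so that the walls are the integer level sets of $\alpha$, $\beta$ and $\alpha+\beta$. For $a\in\Sigma$ define the compact open subgroup
\[N_a=\{(x,y,z)\mid v(x)\geq-\alpha(a),\ v(y)\geq-\beta(a),\ v(z)\geq-(\alpha+\beta)(a)\}.\]
Let $X_D$ be the quotient of $N\times\Sigma$ in which $(n,a)$ and $(n',a)$ are identified when $n\inv n'\in N_a$. The group $\Z^2$ acts on $N$ by $(i,j)\cdot(x,y,z)=(t^ix,t^jy,t^{i+j}z)$, and on $\Sigma$ by the translation $w$ with $\alpha(w)=-i$ and $\beta(w)=-j$. So $S=N\rtimes\Z^2$ acts on the complex $X_D$, properly and transitively on vertices.

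\subsection{The embedding}

\begin{prop}\label{prop:example}
The complex $X_D$ is an exotic, locally finite $\tilde A_2$-building. It embeds quasi-isometrically in the Bruhat--Tits building of $\SL_{2d+2}(K)$.
\end{prop}

\demo The group $N_0$ acts on the link of the vertex $(1,0)$ through its reduction $\bar N=D^3$ modulo $t$. This link is the union of the $\bar N$-translates of a hexagon. The stabilizer of a cell of the hexagon is defined by the vanishing of the coordinates whose root is negative on that cell.

The group $\bar N$ also acts on the projective plane over $D$, by $(\xi,\eta)\mapsto(\xi+y,\ \eta+x\xi+z)$ on affine points. The two axes and the line at infinity form an apartment that is a strict fundamental domain for this action, with the same stabilizers. So every link of $X_D$ is the plane over $D$.

The maps $(n,a)\mapsto(n,a+s\rho)$, $s\geq0$, are well defined, and they push any compact set into the plane $\{1\}\times\Sigma$. Hence $X_D$ is simply connected, and it is a building by Tits' local characterization \cite{Ti}. Its links are not Desarguesian, so it is exotic.

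Let $S$ act on the $K$-vector space $R\oplus R\oplus K$ by
\[\pi(x,y,z)(\eta,\xi,\lambda)=(\eta+x\xi+\lambda z,\ \xi+\lambda y,\ \lambda),\qquad \pi(i,j)=\mathrm{diag}(t^{i+j},t^j,1).\]
This is a continuous representation in $\GL_{2d+1}(K)$, so it is coarsely Lipschitz for word metrics. For $s=(x,y,z)\cdot(i,j)$, put $T=\log\max(\|\pi(s)\|,\|\pi(s)\inv\|)$. The diagonal entries show that $|i|$ and $|j|$ are $O(T+1)$. The other entries then show that $-v(x)$, $-v(y)$ and $-v(z)$ are at most $O(T+1)$. So an element of $\Z^2$ of length $O(T+1)$ conjugates $(x,y,z)$ into $N_0$, and the word length of $s$ is $O(T+1)$.

Thus $\pi$ is a quasi-isometric embedding. Finally, $S$ is quasi-isometric to $X_D$, and $\GL_{2d+1}(K)$ embeds quasi-isometrically in $\SL_{2d+2}(K)$.\cqfd

\end{document}
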